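\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\sect}[1]{\par\bigskip\noindent{\bf #1}\par\medskip}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1:}}
\newcommand{\pf}{\par\noindent{\bf Proof:} }
\newcommand{\gap}{\par\medskip}
\newcommand{\rf}[1]{\par\noindent[#1]}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Outer actions of compact Lie groups on prime $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a pointwise outer action of a compact Lie group with semisimple
Lie algebra on a separable simple $C^*$-algebra is a quasi-product action.
In particular, the crossed product and the fixed point algebra are prime, and
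there is an invariant pure state. For an arbitrary compact Lie group, the only
further obstruction comes from the connected centre of the identity component.
We also extend Izumi's criterion for quasi-product actions of compact groups
to fixed point algebras that are not simple.
\end{abstract}

\sect{0. Introduction}

Let $\alpha$ be an action of a compact group $G$ on a separable $C^*$-algebra
$A$. Ng [18] identified the ideal of $A\rtimes G$ generated by the averaging
projection with the basic construction of $A^G\subseteq A$. Irreducible
representations of $A^G$ therefore correspond to those irreducible
representations of $A\rtimes G$ which have an invariant vector. We apply this
correspondence to generic representations, in order to decide when Kishimoto's
theorem [14] on outer actions of discrete groups has a counterpart for $G$.

\gap
Simplicity of the crossed product is too much to ask (see Remark 4.5(a)). The
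appropriate conclusion was isolated by Bratteli, Elliott and Kishimoto [6]. A
faithful action is {\it quasi-product} if some faithful irreducible
representation of $A$ remains irreducible on $A^G$. The problem is whether this
follows from the outerness of the individual automorphisms. It does for finite
groups, and it does not for the circle. The criteria known for infinite groups
assume something about the fixed point algebra or the dual action (see [5],
[6] and [11]). The most recent one, due to Izumi [12], requires $A^G$ to be
simple and to have trivial relative commutant. As far as we know, it has been
open whether an outer action of $SU(2)$ on a simple $C^*$-algebra must have a
prime crossed product, or an invariant pure state.

\gap
We solve the problem for compact Lie groups (see Theorem 4.4). If $A$ is prime,
then $\alpha$ is quasi-product if and only if $\alpha_g$ is properly outer for
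every $g\neq e$ and the restriction of $\alpha$ to the connected centre of
$G^0$ is quasi-product. When the Lie algebra is semisimple, the second
condition is void.

\gap
In Section 1, we show that an intertwiner which exists in a generic
representation is a local multiplier. In Section 2, we combine this with the
basic construction to extend Izumi's theorem (see Theorem 2.4). Here $G$ need
not be a Lie group.

\gap
Section 3 contains the facts about factors that we need as tools. We prove them
in full, since we know of no published proofs. In Section 4, we prove the main
theorem by attaching a normal subgroup of $G$ to a generic representation of
$A$. Some applications are given in Section 5.

\sect{1. Local multipliers of Hilbert bimodules}

Ideals are closed and two-sided, and representations are non-degenerate. In
this section, $D$ is a non-zero separable prime $C^*$-algebra. Its pure state
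space $P(D)$ is Polish. A property holds for {\it generic} $\omega$ if it holds
on a comeagre subset of $P(D)$. We write $(\pi_\omega,\cH_\omega,\xi_\omega)$
for the GNS triple.

\st{Lemma 1.1}
(a) Suppose that a subset of $P(D)$ has the Baire property, and that membership
of $\omega$ depends only on the equivalence class of $\pi_\omega$. Then this
subset is meagre or comeagre.
\par\noindent
(b) $\pi_\omega$ is faithful for generic $\omega$.
\par\noindent
(c) If some faithful irreducible representation of $D$ is irreducible on a
$C^*$-subalgebra $C$, then so is $\pi_\omega$ for generic $\omega$.
\pf
There is a faithful irreducible representation, and the vector states of any
such representation are dense in $P(D)$ (see [7, 3.9.1 and 3.4.1]). By
Kadison's transitivity theorem, they form one orbit of the unitary group of the
unitalisation. Hence (a) is the topological zero-one law [13, 8.46], and it
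remains to see that the sets in (b) and (c) are $G_\delta$. For (b), this holds
because $\|\pi_\omega(a)\|$ is lower semicontinuous in $\omega$. For (c), let
$(a_i)$ be dense in the unit ball of $D$. By Kaplansky's theorem,
$\pi_\omega(C)$ is irreducible if and only if for all $m,n$ there is a
contraction $c\in C$ with $\|\pi_\omega((a_m-c)a_i)\xi_\omega\|<1/n$ for
$i\leq n$.

\gap
Let $X$ be a separable right Hilbert $D$-module with a non-degenerate left
action of $D$ by adjointable operators. If $(\pi,\cH)$ is a representation of
$D$, then $D$ acts on $X\otimes_\pi\cH$, and we put $L_x\xi=x\otimes\xi$.

Let $J$ be a non-zero ideal with approximate unit $(j_n)$, and let $S:J\to X$
be a bounded right module map. If $\pi$ is faithful and irreducible, then
$L_{S(j_n)}$ converges strongly to the unique operator $S_\pi$ with
$S_\pi\pi(j)=L_{S(j)}$ for $j\in J$. Since $\|L_x\|=\|x\|$, we have
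$\|S_\pi\|=\|S\|$. In particular, restricting $S$ to a smaller non-zero ideal
does not change its norm.

\st{Definition 1.2}
$X_\loc$ is the completion of the inductive limit, over the non-zero ideals
$J$, of the spaces of bounded right module maps $J\to X$. It is a $D$-bimodule
with $(dS)(j)=dS(j)$ and $(Sd)(j)=S(dj)$. An element $S$ is {\it central} if
$dS=Sd$ for all $d\in D$.

\gap
The map $S\mapsto S_\pi$ extends to an isometric bimodule map on $X_\loc$. Let
$\cK_\omega$ be the space of $D$-intertwiners from $\cH_\omega$ to
$X\otimes_{\pi_\omega}\cH_\omega$. By Schur's lemma it is a Hilbert space, and
$\langle T\xi,T'\eta\rangle=\langle T,T'\rangle\langle\xi,\eta\rangle$.

\st{Lemma 1.3}
For $x\in X$, the function
$d_x(\omega)=\operatorname{dist}(x\otimes\xi_\omega,\cK_\omega\xi_\omega)$ is
lower semicontinuous on $P(D)$.
\pf
Let $Q$ be the projection onto $\cK_\omega\xi_\omega$ and put
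$m_x(\omega)=\|Q(x\otimes\xi_\omega)\|$. Then
$d_x(\omega)^2=\omega(\langle x,x\rangle)-m_x(\omega)^2$. For a positive
contraction $c\in D$ and $T\in\cK_\omega$, we have
$T\xi_\omega=cT\xi_\omega+T(\xi_\omega-\pi_\omega(c)\xi_\omega)$. Hence
\[
m_x(\omega)\leq\omega(\langle cx,cx\rangle)^{1/2}
+\|x\|\,\|\xi_\omega-\pi_\omega(c)\xi_\omega\|.
\]
The right hand side is continuous in $\omega$. The support projection of
$\omega$ in $D^{**}$ fixes $\xi_\omega$ and acts as $Q$ on
$X\otimes\cH_\omega$. Letting $c$ tend strongly to it, we see that $m_x$ is the
infimum of these continuous functions. Thus $m_x$ is upper semicontinuous.

\st{Theorem 1.4}
For generic $\omega$, every $T\in\cK_\omega$ is the image of a central element
of $X_\loc$.
\pf
A semicontinuous function is continuous at a comeagre set of points, and
$|d_x-d_{x'}|\leq\|x-x'\|$. So for generic $\omega$, the representation
$\pi=\pi_\omega$ is faithful and every $d_x$ is continuous at $\omega$. Fix such
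an $\omega$, write $\xi_0=\xi_\omega$, and let $T\in\cK_\omega$ and $\eps>0$.

As $\xi_0$ is cyclic, there is $x\in X$ with $\|x\otimes\xi_0-T\xi_0\|<\eps$.
Then $d_x<\eps$ on a neighbourhood $O$ of $\omega$. By excision [1, 2.2], there
are positive contractions $h$ with $\omega(h)=1$ that make
$\|hah-\omega(a)h^2\|$ arbitrarily small on any given finite set of elements
$a$. Put $h'=(h-1+t)_+$ with $0<t<1$, and let $\cH_0$ be the closure of the
range of $\pi(h')$. Then $\xi_0\in\cH_0$, and $\|\pi(h)\xi-\xi\|\leq t$ for unit
vectors $\xi\in\cH_0$. For suitable $h$ and $t$, the states of all these vectors
lie in $O$. So for each of them there is $T_\xi\in\cK_\omega$ with
\[
\|x\otimes\xi-T_\xi\xi\|<\eps .
\]

We claim that $T_\xi$ is almost independent of $\xi$. Let $\eta\in\cH_0$ be a
unit vector orthogonal to $\xi_0$, and put $\zeta=(\xi_0+\eta)/\sqrt2$. By
linearity of $L_x$,
\[
\|(T-T_\zeta)\xi_0+(T_\eta-T_\zeta)\eta\|<(2+\sqrt2)\eps .
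\]
The two summands are orthogonal, so $\|T-T_\eta\|<5\eps$. Therefore
$\|x\otimes\eta-T\eta\|<6\eps$, and $\|(L_x-T)|_{\cH_0}\|\leq7\eps$.

Let $J$ be the ideal generated by $h'$. The Hilbert $J$-module
$\overline{h'D}$ is full, so it contains a sequence $(b_i)$ with
$\sum b_i^*b_i=1$ strictly in $M(J)$ (see [16, 7.3]). Define
\[
S(j)=\sum_i b_i^*\,x\,b_i\,j\qquad(j\in J). \tag{1}
\]
The sum over a finite set of indices has norm at most
$\|x\|\,\|\sum j^*b_i^*b_ij\|^{1/2}$, where the last sum is over the same set.
So the series converges and $S$ is a bounded module map. Moreover,
$T=\sum b_i^*T\pi(b_i)$, and hence
\[
S_\pi-T=\sum_i b_i^*(L_x-T)\pi(b_i).
\]
The row $(b_i^*)$ and the column $(\pi(b_i))$ are contractions, and each
$\pi(b_i)$ has its range in $\cH_0$. Thus $\|S_\pi-T\|\leq7\eps$. It follows that
$T$ is the image of an element of $X_\loc$, which is central because $T$ is an
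intertwiner.

\gap
Recall from [2] that $M_\loc(D)$ is the $C^*$-inductive limit of the algebras
$M(J)$ for $J\neq0$. A faithful irreducible representation of $D$ extends
faithfully to it. As in [20], an automorphism is {\it properly outer} if no
unitary of $M_\loc(D)$ implements it. For simple $D$, this just means that it is
outer. The next result is essentially in [14] and [19]. The relation between
Kishimoto's condition and generic pure states is studied further in [15].

\st{Corollary 1.5}
If $\beta$ is a properly outer automorphism of $D$, then
$\pi_\omega\circ\beta$ is inequivalent to $\pi_\omega$ for generic $\omega$.
\pf
Take $X=D$ with left action $d\cdot x=\beta(d)x$. The series
$\sum\beta(b_i)^*xb_i$ in (1) converges strictly to a multiplier of the
non-zero ideal $J\cap\beta(J)$. Hence for $\omega$ as in the proof above, a
unitary in $\cK_\omega$ would belong to $\pi_\omega(M_\loc(D))$.

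\sect{2. Fixed point algebras and quasi-product actions}

In this section, $G$ is a second countable compact group and $\alpha$ is a
faithful action on a non-zero separable $C^*$-algebra $A$.

\st{Definition 2.1}
$\alpha$ is {\it quasi-product} if there is a faithful irreducible
representation of $A$ whose restriction to $A^G$ is irreducible.

\gap
By [6, Theorem 3.1], such a representation exists if and only if
\[
\sup\{\|xdy\|:d\in A^G,\ \|d\|\leq1\}=\|x\|\,\|y\|\qquad(x,y\in A). \tag{2}
\]

Put $D=A^G$, $B=A\rtimes G$ and $E=\int\alpha_g\,dg$. Let $\lambda_g\in M(B)$ be
the canonical unitaries and $p=\int\lambda_g\,dg$. The algebra $D$ contains an
approximate unit of $A$. Let $\cF$ be the completion of $A$ for the inner
product $E(a^*b)$. We use the following result from [18, 1.6, 2.4 and 2.14(b)]
(for groups, see also [22]). The closed linear span $I$ of $ApA$ is an ideal of
$B$, and it is isomorphic to the basic construction $\cK(\cF)$ by the map sending
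$apb$ to the operator $c\mapsto aE(bc)$. In particular, $I$ is Morita equivalent
to $D$.

For $\sigma\in\hat G$ with character $\chi_\sigma$, let $A_\sigma$ be the
spectral subspace. If $x\in A_\sigma$, then
$x=\dim\sigma\int\overline{\chi_\sigma(g)}\alpha_g(x)\,dg$, and the
Cauchy--Schwarz inequality gives
\[
\|E(x^*x)\|^{1/2}\leq\|x\|\leq\dim\sigma\,\|E(x^*x)\|^{1/2}. \tag{3}
\]
So $A_\sigma$ is a Hilbert $D$-bimodule of the kind considered in Section 1, and
$\cF=\bigoplus_\sigma A_\sigma$.

For a unitary representation $U$ of $G$ on a finite dimensional space $V_U$, let
$\theta_U:B\to B\otimes\cL(V_U)$ be given by
$\theta_U(a\lambda_g)=a\lambda_g\otimes U_g$. It is injective, because
$\bar U\otimes U$ contains the trivial representation. If $\Lambda=(\pi,u)$ is a
covariant representation, we write
\[
\Lambda\otimes U=(\pi\otimes1,u\otimes U)=(\Lambda\otimes{\rm id})\theta_U .
\]
If $\pi$ and $U$ are irreducible, then Schur's lemma shows that
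$\Lambda\otimes U$ is irreducible, and that it is inequivalent to $\Lambda$
unless $U$ is trivial. We denote the left regular representation of $G$ by
$\ell$.

\st{Lemma 2.2}
Suppose that $D$ is prime and that $(A_\sigma)_\loc$ has no non-zero central
element for any non-trivial $\sigma$. Then $A$ has an invariant pure state whose
covariant GNS representation is faithful on $B$.
\pf
By Theorem 1.4, there is $\omega\in P(D)$ such that $\pi_\omega$ is faithful and
is not contained in $A_\sigma\otimes\cH_\omega$ for any non-trivial $\sigma$. Let
$\Lambda=(\pi,u)$ be the induced covariant representation on
$\cF\otimes\cH_\omega$. It is the GNS representation of $\omega\circ E$, and it
is faithful on $A$ and on $I\cong\cK(\cF)$. An operator in $\pi(A)'$ restricts to
a $D$-intertwiner on the subspace $\cH_\omega=D\otimes\cH_\omega$. By the choice
of $\omega$, it acts as a scalar there. As this subspace is cyclic, $\pi$ is
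irreducible.

Let $I_0$ be the kernel of $\Lambda$, so that $I_0I=0$. If
$A_{\bar\sigma}\neq0$, then $\Lambda\otimes\sigma$ is irreducible and has a
non-zero invariant vector. So it does not vanish on $I$, and hence it vanishes
on $I_0$. This means that $\theta_U(I_0)\subseteq I_0\otimes\cL(V_U)$ for
$U=\sigma$.

The class of all $U$ with this property is closed under tensor products and
subrepresentations. It contains the spectrum of $\alpha$, which is closed under
conjugation and separates the points of $G$. By the Stone--Weierstrass theorem,
it contains $\hat G$. Thus $(\pi\otimes1,u\otimes\ell)$ vanishes on $I_0$. This
representation is equivalent to the regular representation induced from $\pi$,
which is faithful. Hence $I_0=0$.

\gap
The next implication belongs to the circle of results in [6]. We include a short
proof of the form that we need.

\st{Lemma 2.3}
Let $\Lambda=(\pi,u)$ be a faithful representation of $B$ on $\cH$ with $\pi$
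irreducible. Then $\alpha$ is quasi-product. If $G$ is non-trivial, then
$\Lambda(B)$ contains no non-zero compact operator.
\pf
We may assume that there is a non-trivial $\sigma\in\hat G$. Then $\Lambda$ and
$\Lambda\otimes\sigma$ are inequivalent faithful irreducible representations.
This is impossible if $\Lambda(B)$ contains the compact operators. So neither
$\Lambda(B)$ nor $\Lambda(M(B))$ contains a non-zero compact operator. By Glimm's
lemma [7, 11.2.1], every state of $M(B)$ is a weak* limit of vector states of
$\Lambda$.

Let $x,y\in A$ have norm one and let $\eps>0$. Choose unit vectors $\xi_0,\eta_0$
with $\|\pi(y^*)\xi_0\|>1-\eps$ and $\|\pi(x)\eta_0\|>1-\eps$. Let $f\in L^2(G)$
be a unit vector supported near $e$. Consider the states of $M(B)$ given by
$\xi_0\otimes f$ and $\eta_0\otimes f$ in $(\pi\otimes1,u\otimes\ell)$. The
unitary $(W\zeta)(g)=u_g^*\zeta(g)$ carries $u\otimes\ell$ to $1\otimes\ell$, and
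it almost fixes both vectors. So if the support of $f$ is small enough, the
restrictions of the two states to $C^*(G)$ are at distance less than $\eps$.

Since $C^*(G)$ is a direct sum of matrix algebras, weak* convergence of its
states to a state is norm convergence. We thus find unit vectors
$\xi,\eta\in\cH$ with $\|\pi(y^*)\xi\|>1-\eps$ and $\|\pi(x)\eta\|>1-\eps$, whose
states on $u(G)''$ are at distance less than $\eps$. By the Powers--St{\o}rmer
inequality, the canonical vectors $\xi',\eta'$ of these states in the standard
form of $u(G)''$ satisfy $\|\xi'-\eta'\|\leq\sqrt\eps$. Let $v_1,v_2$ be the
intertwining partial isometries that take $\xi$ to $\xi'$ and $\eta$ to $\eta'$.
Then $v=v_2^*v_1\in u(G)'$ satisfies $\|v\xi-\eta\|\leq\sqrt\eps$. As
$\|\pi(yy^*)\xi-\xi\|\leq\sqrt{2\eps}$, we get
\[
\|\pi(x)v\pi(y)\|\geq1-\eps-\sqrt\eps-\sqrt{2\eps}.
\]
Averaging $\pi(A)''=\cL(\cH)$ over $G$ gives $u(G)'=\pi(D)''$. Kaplansky's
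theorem now yields (2).

\st{Theorem 2.4}
Let $\alpha$ be a faithful action of a second countable compact group $G$ on a
separable $C^*$-algebra $A$. The following are equivalent.
\par\noindent
(i) $\alpha$ is quasi-product.
\par\noindent
(ii) $\Pi(A^G)'\cap\Pi(A)''=\C$ for some faithful representation $\Pi$ of $A$.
\par\noindent
(iii) $A^G$ is prime, and $(A_\sigma)_\loc$ has no non-zero central element for
any non-trivial $\sigma\in\hat G$.
\par\noindent
(iv) $A$ has an invariant pure state whose covariant GNS representation is
faithful on $A\rtimes G$.
\pf
Clearly (i) implies (ii). By Lemmas 2.2 and 2.3, it remains to show that (ii)
implies (iii). As $\Pi(D)''$ is a factor, every non-zero ideal $J$ of $D$ acts
non-degenerately. So $D$ is prime.

For a bounded module map $S:J\to A_\sigma$, let $S^\Pi\in\Pi(A)''$ be the strong
limit of $\Pi(S(j_n))$. Then $S^\Pi\Pi(j)=\Pi(S(j))$, and
$\|S\|\leq\|S^\Pi\|\leq\dim\sigma\,\|S\|$ by (3). We obtain an injective bimodule
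map from $(A_\sigma)_\loc$ to $\Pi(A)''$. It sends a central element to a scalar
$\mu$. If $\|S^\Pi-\mu\|\leq\eps$, then $\|S(j)-\mu j\|\leq\eps\|j\|$ for $j\in J$.
Applying $E$, which vanishes on $A_\sigma$, we get $|\mu|\leq\eps$. Thus $\mu=0$.

\st{Remark 2.5}
Suppose that $D$ is simple. A central element of $(A_\sigma)_\loc$ is then a
bimodule map $S:D\to A_\sigma$, and $S(j_n)$ converges strictly to an element of
$D'\cap M(A)$. If this element is a scalar and $\sigma$ is non-trivial, then
$S=0$ as above. So Theorem 2.4 contains [12, Theorem 1.1], which says that a
faithful action with $D$ simple and $D'\cap M(A)=\C$ is quasi-product.

\sect{3. Actions of compact Lie groups on factors}

We will verify condition (ii) of Theorem 2.4 by means of Proposition 3.6. We
treat ergodic actions first, then outer actions of semisimple groups, and
finally allow a central torus.

\gap
Let $G$ be a connected semisimple compact Lie group acting ergodically on a
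factor $F$. By [10], the invariant state $\tau$ is a faithful trace, and each
irreducible representation occurs with multiplicity at most its dimension. Fix
an invariant inner product on the Lie algebra, a maximal torus, and a set of
positive roots with half sum $\varrho$. Let $F_L$ be the sum of the spectral
subspaces with highest weight $\nu$ satisfying $|\nu|\leq L$. Then
\[
F_L^*=F_L,\qquad F_LF_{L'}\subseteq F_{L+L'},\qquad \dim F_L\leq C(1+L)^m
\]
for some constants $C$ and $m$. The Casimir eigenvalue for $\nu$ is
$|\nu|^2+2\langle\nu,\varrho\rangle$. We use the Araki--Yamagami inequality [4]
\[
\|\,|a|-|b|\,\|_2\leq\sqrt2\,\|a-b\|_2. \tag{4}
\]
For self-adjoint $a,b\in F$ it holds with constant one, by the spectral theorem
for left multiplication by $a$ and right multiplication by $b$. The general case
follows by passing to off-diagonal self-adjoint $2\times2$ matrices.

\st{Lemma 3.1}
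Let $x\in F$ be a highest weight vector of weight $\nu\neq0$ with $\|x\|_2=1$. Let
$y=|x|$, and let $y_\mu$ be its spectral components. Then
\par\noindent
(a) $\sum_\mu|\mu|^2\|y_\mu\|_2^2\leq4|\varrho|\,|\nu|$;
\par\noindent
(b) $\|y-\tau(y)\|_2\geq\delta$, where $\delta=10^{-5}$.
\pf
(a) Let $(Y_a)$ be an orthonormal basis of the orthogonal complement of the Lie
algebra of the torus. Then $\sum_a\|Y_ax\|_2^2=2\langle\nu,\varrho\rangle$. By
(4), $y$ is in the domain of $Y_a$ and $\|Y_ay\|_2\leq\sqrt2\|Y_ax\|_2$. Since $y$
is fixed by the torus, the Casimir form at $y$ is at most
$4\langle\nu,\varrho\rangle$.

(b) Choose a simple root $\beta$ with $n=\langle\nu,\beta^\vee\rangle\geq1$, and
let $X_\pm$ be its raising and lowering operators. We have $X_+x=0$,
$\|X_-x\|_2^2=n$ and $\|X_-^2x\|_2^2=2n(n-1)$. Put $z=n^{-1/2}X_-x$. For
$\zeta\in\C$, the element $Y_\zeta=n^{-1/2}(\zeta X_--\bar\zeta X_+)$ of the Lie
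algebra satisfies $Y_\zeta x=\zeta z$ and $\|Y_\zeta^2x\|_2\leq\sqrt3|\zeta|^2$.
Hence $\|\alpha_{\exp Y_\zeta}(x)-x-\zeta z\|_2\leq|\zeta|^2$.

Suppose that (b) fails. Then $\|y-1\|_2\leq2\delta$, so $\|x-v\|_2\leq2\delta$ for
some unitary $v\in F$. Put $b_\zeta=\alpha_{\exp Y_\zeta}(v)-v$. Then
\[
\|b_\zeta\|\leq2,\qquad \|b_\zeta-\zeta z\|_2\leq4\delta+|\zeta|^2,\qquad
v^*b_\zeta+b_\zeta^*v=-b_\zeta^*b_\zeta .
\]
Take $|\zeta|=t=1/300$, so that $\delta\leq t^2$ and $\|b_\zeta\|_2\leq2t$. We get
$\|\zeta v^*z+\bar\zeta z^*v\|_1\leq14t^2$. Using $\zeta=t$ and $\zeta=it$, we
obtain $\|z\|_1\leq14t<1/20$. On the other hand, $\zeta=1/5$ gives
\[
2\|z\|_1\geq|\tau(z^*b_\zeta)|\geq\tfrac15-\tfrac1{25}-4\delta>\tfrac1{10}.
\]
This is a contradiction.

\gap
Given $R>0$, let $a_1,\dots,a_k$ be a self-adjoint orthonormal basis of $F_R$. The
tensor $\sum a_i\otimes a_i$ is invariant, so $\sum a_i^2=k$. Put
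\[
\Phi(x)=\frac12\,x+\frac1{2k}\sum_i a_ixa_i .
\]
This is a positive contraction on $L^2(F)$ which fixes $1$ and commutes with $G$.
Moreover, $4k\langle(1-\Phi)x,x\rangle=\sum_i\|[a_i,x]\|_2^2$. Let $\gamma(L)$ be
the least eigenvalue of $1-\Phi$ on $F_L\ominus\C$, or $1$ if this space is zero.
The next estimate is of the type known from the Solovay--Kitaev theorem (compare
[24]).

\st{Lemma 3.2}
There are $R,b,c>0$ such that $\gamma(L)\geq c(\log L)^{-b}$ for all $L\geq2$.
\pf
Put $\kappa=(8|\varrho|)^{1/2}/\delta$. We first show that, for any $R$,
\[
\gamma(L)\geq\tfrac14\delta^2\,\gamma(\kappa\sqrt L). \tag{5}
\]
We may assume that $F_L\neq\C$. The eigenspace for $\gamma(L)$ contains a highest
weight vector $x$ with $\|x\|_2=1$, whose weight is non-zero by ergodicity. Put
$y=|x|$. Applying (4) to $x$ and $e^{ita_i}xe^{-ita_i}$ and letting $t\to0$, we get
$\|[a_i,y]\|_2\leq\sqrt2\|[a_i,x]\|_2$. So
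$\langle(1-\Phi)y,y\rangle\leq2\gamma(L)$. By Lemma 3.1, the component of $y$ in
$F_{\kappa\sqrt L}\ominus\C$ has squared norm at least $\delta^2/2$. Since $\Phi$
preserves spectral subspaces, (5) follows.

Let $L_j=\kappa^2\,2^{2^j}$, so that $\kappa\sqrt{L_{j+1}}=L_j$. As $F$ is a factor
and $F_{L_0}$ is finite dimensional, we can choose $R$ such that only the scalars
in $F_{L_0}$ commute with $F_R$. Then $\gamma(L_0)>0$ and
$\gamma(L_j)\geq(\delta^2/4)^j\gamma(L_0)$. The lemma follows because $\gamma$ is
non-increasing.

\gap
The question answered by the next proposition goes back to [10]. The case of
$SU(2)$ is due to Wassermann [25].

\st{Proposition 3.3}
If a compact Lie group $G$ with semisimple Lie algebra acts ergodically on a
factor $F$, then $F$ is finite dimensional.
\pf
The factor $F$ is finite and $F^{G^0}$ is finite dimensional. Cutting down by a
minimal projection of $F^{G^0}$, we may assume that $G$ is connected.

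Let $x_1,\dots,x_d$ be an orthonormal basis of an irreducible subspace with
highest weight $\nu$, where $L=|\nu|$ is large. Then $\sum x_ix_i^*=d$, and so
$\sum_{i,l}\|x_i^*x_l\|_2^2=d^2$. Take $R$ as in Lemma 3.2. We can write
$\Phi^n(x)=\sum_{j=1}^r w_j^*xw_j$ with $w_j\in F_{nR}$. By expanding in a basis of
$F_{nR}$ and diagonalising, we can arrange that $r\leq\dim F_{nR}$.

The matrix $[\Phi^n(x_i^*x_l)]\in M_d(F)$ equals $W^*W$, where $W=[x_lw_j]_{j,l}$
has $r$ rows. Hence its kernel projection has trace at least $d-r$ with respect to
${\rm Tr}\otimes\tau$. Since $x_i^*x_l-\delta_{il}\in F_{2L}\ominus\C$, we get
\[
d-r\leq\sum_{i,l}\|\Phi^n(x_i^*x_l-\delta_{il})\|_2^2\leq d^2e^{-2n\gamma(2L)}.
\]
For $n=\lceil(\log L)^{b+2}\rceil$ and large $L$, the right hand side is at most
one. Thus $d\leq1+C(1+nR)^m$. But by Weyl's dimension formula and semisimplicity,
$d$ grows at least linearly in $L$. So only finitely many $\nu$ occur.

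\gap
Now let a compact Lie group $G$ act on a factor $M$ with separable predual, and put
$N=M'\cap(M\rtimes G)$. We also write $\alpha_g$ for $\Ad\lambda_g$ on $N$. An
element is {\it $G$-finite} if its orbit spans a finite dimensional space.

The Fourier algebra $A(G)$ acts contractively on $M\rtimes G$ by normal
$M$-bimodule maps, with $f\cdot(a\lambda_g)=f(g)a\lambda_g$. This action preserves
$N$, and $\theta_U(y)=[U_{ij}\cdot y]$ is a normal homomorphism. We use three
standard facts (see [8] and [17]).
\par\noindent
(F1) A function in $A(G)$ that vanishes at $s$ is a norm limit of functions that
vanish near $s$.
\par\noindent
(F2) An ideal of $A(G)$ contains every function that vanishes near its set of common
zeros.
\par\noindent
(F3) If $H$ is a closed normal subgroup, then $M\rtimes H$ consists of those $y$
with $k\cdot y=k(e)y$ for all $k\in A(G/H)$.

\gap
Let $\Sigma$ be the set of common zeros of the ideal $\{f:f\cdot N=0\}$. This is the
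Arveson spectrum of the dual coaction on $N$. It is closed and invariant under
conjugation.

\st{Lemma 3.4}
Let $s\in\Sigma$ and let $q$ be a non-zero central projection of $N$. There are
$y_j\in N$ with $\|qy_j\|=1$ such that
\[
\|q(\theta_U(y_j)-y_j\otimes U_s)\|\to0\qquad\mbox{and}\qquad
\|q(y_jc-\alpha_s(c)y_j)\|\to0
\]
for all $U$ and all $G$-finite $c\in N$.
\pf
We first show that $q(f\cdot N)=0$ implies $f\cdot N=0$. Let $r$ be the central
projection such that $Nr$ is the weakly closed ideal generated by $f\cdot N$. Since
$A(G)$ is commutative, $\theta_U$ maps $f\cdot N$, and hence $Nr$, into
$Nr\otimes\cL(V_U)$. Thus $\theta_U(r)\leq r\otimes1$ for all $U$. By unitarity of
$U$ and multiplicativity of $\theta_U$,
\[
(U_{il}\cdot(1-r))\,r=\sum_jU_{ij}\cdot\big((1-r)(\overline{U_{lj}}\cdot r)\big)=0 .
\]
So $\theta_U(r)=r\otimes1$, and $r\in M\cap N=\C$ by (F3). As $qr=0$, we get $r=0$.

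Put $\|f\|_q=\sup\{\|q(f\cdot y)\|:y\in N,\ \|y\|\leq1\}$. Then
$\|kf\|_q\leq\|k\|\,\|f\|_q$, and $\|f\|_q\neq0$ whenever $f(s)\neq0$. Choose $f_j$
with $\|f_j\|_q=1$ and with supports shrinking to $s$. By (F1),
$\|(k-k(s))f_j\|_q\to0$ for all $k\in A(G)$. Take $y_j=f_j\cdot y_j'$ with
$\|y_j'\|\leq2$ and $\|qy_j\|=1$. Then
\[
\|q(k\cdot y_j-k(s)y_j)\|\to0\qquad(k\in A(G)),
\]
which gives the first limit.

For the second, write $\alpha_g(c)=\sum_ik_i(g)c_i$ with $c_i\in N$ and
$k_i\in A(G)$. Then $yc=\sum_ic_i(k_i\cdot y)$ for all $y\in M\rtimes G$, because this
holds for $y=a\lambda_g$. Now put $y=y_j$.

\st{Proposition 3.5}
Suppose that the Lie algebra of $G$ is semisimple and that $\alpha_g$ is outer on $M$
for every $g\neq e$. Then $N=\C$ and $(M^G)'\cap M=\C$.
\pf
The second statement follows from the first. Indeed, $M\rtimes G$ is then a factor,
so it is isomorphic to the basic construction of $M^G\subseteq M$. Thus $N$ is
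anti-isomorphic to $(M^G)'\cap M$.

The first statement is well known for finite groups. We use induction on the
dimension and the number of components. Let $H$ be the closed subgroup generated by
$\Sigma$. It is normal, so its Lie algebra is semisimple. By (F1) for $G/H$, (F2) and
(F3), we have $N\subseteq M\rtimes H$. So we may assume that $H=G$. It suffices to show
that $G^0$ then acts by inner automorphisms, since this forces $G$ to be finite.

We first determine the structure of $N$. Let $c$ be a $G$-finite element of the centre
$\cZ(N)$ and let $s\in\Sigma$. If $\alpha_s(c)\neq c$, then $|\alpha_s(c)-c|$ is bounded
below on some non-zero central projection $q$. This contradicts Lemma 3.4. So $G$ fixes
$\cZ(N)$. Conversely, $N^G$ commutes with $M\rtimes G$. Hence $N^G=\cZ(N)$.

The central decomposition (see [23, X.3]) now gives ergodic actions of $G$ on factors.
By Proposition 3.3,
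\[
N=\bigoplus_nL^\infty(Y_n)\otimes M_n(\C),
\]
where $G$ acts fibrewise. Only finitely many irreducible representations of $G$ have
dimension at most $n^2$, so each summand consists of $G$-finite elements. Let $K$ be the
universal cover of $G^0$. The action of $K$ on each fibre lifts uniquely to a
homomorphism into $SU(n)$. These lifts define a homomorphism $w$ from $K$ to the unitary
group of $N$ with $\Ad w_g=\alpha_g|_N$.

Next, fix $U$ and put $\beta_g=\alpha_g\otimes\Ad U_g$. We claim that $\beta$ fixes every
$b\in N\otimes\cL(V_U)$ that commutes with $\theta_U(N)$. Suppose that
$b'=\beta_s(b)-b\neq0$ for some $s\in\Sigma$. Choose $q$ in one summand, and $\eps>0$, such
that $b'$ has norm at least $\eps$ in almost every fibre over $q$. Let $y_j$ be as in
Lemma 3.4. Since $[\theta_U(y_j),b]=0$, the two limits there give
\[
\|qb'(y_j\otimes U_s)\|\to0 .
\]
The second limit also shows that $qy_jy_j^*$ asymptotically commutes with $M_n(\C)$. So
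$\|qy_jy_j^*-z_j\|\to0$ for some $z_j\in\cZ(N)q$ with $\|z_j\|\to1$. Then
$\eps\|z_j\|\leq\|b'z_j\|\to0$, which is absurd. This proves the claim.

Finally, $\beta_g\theta_U=\theta_U\alpha_g$, so
\[
c_g=\theta_U(w_g)^*(w_g\otimes U_g)\qquad(g\in K)
\]
commutes with $\theta_U(N)$. Hence $c$ is a homomorphism. By the claim, $c_g$ is fixed by
$\beta_h=\Ad(\theta_U(w_h)c_h)$, and so $c_g$ commutes with $c_h$. Since $K$ is perfect, $c$
is trivial. Thus $\theta_U(w_g^*\lambda_g)=w_g^*\lambda_g\otimes1$ for all $U$. By (F3),
$w_g^*\lambda_g$ is a unitary of $M$, and it implements $\alpha_g$.

\gap
From now on, $Z$ denotes the identity component of the centre of $G^0$. It is a normal
torus, and $G/Z$ has semisimple Lie algebra. We recall a consequence of the duality theorem
in [3]. If a compact group acts faithfully on a factor and the fixed point algebra has
trivial relative commutant, then every automorphism which is the identity on the fixed
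point algebra comes from the group.

\st{Proposition 3.6}
Suppose that $\alpha_g$ is outer on $M$ for every $g\neq e$ and that $(M^Z)'\cap M=\C$. Then
$(M^G)'\cap M=\C$.
\pf
If $\alpha_g$ agrees on $M^Z$ with $\Ad v$ for a unitary $v\in M$, then
$\Ad v^*\circ\alpha_g=\alpha_z$ for some $z\in Z$ by [3]. By outerness, $g=z$ and $v$ is a
scalar. In particular, $G/Z$ acts outerly on the factor $M^Z$, and $(M^G)'\cap M^Z=\C$ by
Proposition 3.5.

So $Z$ acts ergodically on $(M^G)'\cap M$, which is therefore spanned by unitary
eigenvectors $v$ for $Z$. For such a $v$, the automorphism $\Ad v$ preserves $M^Z$ and fixes
$M^G$. By [3] for $G/Z$, it agrees on $M^Z$ with some $\alpha_g$. Hence $v$ is a scalar by the
first paragraph.

\sect{4. Outer actions on prime $C^*$-algebras}

In this section, $A$ is a non-zero separable prime $C^*$-algebra with an action $\alpha$ of a
compact Lie group $G$. For $\omega\in P(A)$, define a representation on $L^2(G,\cH_\omega)$ by
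\[
(\Pi_\omega(a)\zeta)(g)=\pi_\omega(\alpha_{g^{-1}}(a))\zeta(g),
\]
and put $M_\omega=\Pi_\omega(A)''$. The action extends to $M_\omega$ as $\Ad\ell$.

The elements of $M_\omega$ are decomposable, and $\pi_\omega$ is irreducible. So the centre of
$M_\omega$ is $M_\omega\cap L^\infty(G)$. Being invariant under left translations, it equals
$L^\infty(G/H_\omega)$ for a closed subgroup $H_\omega$. In general $H_\omega$ need not be
normal, and this is the reason for working with generic states.

\st{Lemma 4.1}
There is a closed normal subgroup $H$ of $G$ such that $H_\omega=H$ for generic $\omega$.
\pf
Let $(a_i)$ be dense in $A$, and let $\mathcal B$ be the open unit ball of $C(G)$. By
Kaplansky's theorem, $f\in\mathcal B$ belongs to $M_\omega$ if and only if for every $n$ there
is a contraction $a\in A$ with
\[
\int_G\big\|\big(\pi_\omega(\alpha_{g^{-1}}(a))-f(g)\big)\pi_\omega(a_i)\xi_\omega\big\|^2\,dg
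<\frac1n\qquad(i\leq n).
\]
These integrals are continuous in $(\omega,f)$. So the pairs with $f\in M_\omega$ form a
$G_\delta$ subset of $P(A)\times\mathcal B$.

For open $O\subseteq\mathcal B$, the set $\{\omega:M_\omega\cap O\neq\emptyset\}$ is therefore
analytic, and has the Baire property [13, 21.6]. By Lemma 1.1(a), it is meagre or comeagre.
Letting $O$ run through a countable base, we see that the closed subspace
$M_\omega\cap C(G)=C(G/H_\omega)$ is constant on a comeagre set. This defines $H$.

For $k\in G$, the representation $\Pi_{\omega\circ\alpha_k}$ is a right translate of
$\Pi_\omega$, and $H_{\omega\circ\alpha_k}=k^{-1}H_\omega k$. Since
$\omega\mapsto\omega\circ\alpha_k$ is a homeomorphism of $P(A)$, we get $k^{-1}Hk=H$.

\st{Lemma 4.2}
If $H_\omega=H$, then $\pi_\omega(A^G)''=\pi_\omega(A^H)''$.
\pf
Let $a\in A^H$ and $f\in C(G/H)$. Then $f\Pi_\omega(a)\in M_\omega$. Its average over $G$ lies
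in $M_\omega^G=\Pi_\omega(A^G)''$, which means that
\[
\int_Gf(g)\,\pi_\omega(\alpha_{g^{-1}}(a))\,dg\in\pi_\omega(A^G)''.
\]
Taking probability densities $f$ that concentrate near $H$, we get
$\pi_\omega(a)\in\pi_\omega(A^G)''$.

\st{Lemma 4.3}
Suppose that $\alpha_g$ is properly outer for every $g\neq e$. Then for generic $\omega$, no
non-trivial closed normal subgroup of $G$ acts on $M_\omega$ by inner automorphisms.
\pf
The non-trivial elements of finite order in $G$ fall into countably many conjugacy classes. Let
$\Omega$ be a set of representatives. Every non-trivial closed normal subgroup meets $\Omega$.
Put
\[
G_\omega=\{g\in G:\pi_\omega\circ\alpha_g\mbox{ is equivalent to }\pi_\omega\}.
\]
By Corollary 1.5, this subgroup is disjoint from $\Omega$ for generic $\omega$. It is a Borel
set. Indeed, it is the union of the closed sets
$\{g:\|\omega\circ\alpha_g-\omega\circ\Ad v_n\|\leq1\}$, where $(v_n)$ is dense in the unitary
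group of the unitalisation.

Suppose that a closed normal subgroup $L$ acts on $M_\omega$ by inner automorphisms. For
$l\in L$, the implementing unitary is decomposable, so $g^{-1}lg\in G_\omega$ for almost all
$g\in G$. By Fubini's theorem, there is one $g$ for which this holds for almost all $l\in L$.
Then $G_\omega\cap L$ is a subgroup of full Haar measure in $L$, and so $L\subseteq G_\omega$.
For generic $\omega$, this forces $L$ to be trivial.

\gap
We come to the main theorem.

\st{Theorem 4.4}
Let $\alpha$ be an action of a compact Lie group $G$ on a non-zero separable prime $C^*$-algebra
$A$, and let $Z$ be the identity component of the centre of $G^0$. Then $\alpha$ is quasi-product
if and only if
\par\noindent
(a) $\alpha_g$ is properly outer for every $g\neq e$, and
\par\noindent
(b) the restriction of $\alpha$ to $Z$ is quasi-product.
\par\noindent
In particular, if the Lie algebra of $G$ is semisimple, then $\alpha$ is quasi-product if and
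only if (a) holds.
\pf
Let $\alpha$ be quasi-product, with $\pi$ as in Definition 2.1. Then (b) holds because
$A^Z\supseteq A^G$. A unitary of $M_\loc(A)$ that implements $\alpha_g$ commutes with $A^G$, so its
image under $\pi$ is a scalar. As $\alpha$ is faithful, this gives (a).

For the converse, we use induction on the dimension and the number of components of $G$. The case
of the trivial group is Lemma 1.1(b). Let $H$ be as in Lemma 4.1.

Suppose first that $H\neq G$. As $H$ is normal, the connected centre of $H^0$ lies in $Z$. So (a)
and (b) hold for $H$, and the restriction of $\alpha$ to $H$ is quasi-product. By Lemma 1.1, for
generic $\omega$ the representation $\pi_\omega$ is faithful and irreducible on $A^H$. By Lemma
4.2, it is generically irreducible on $A^G$ as well.

Suppose now that $H=G$. Choose $\omega$ such that $\pi_\omega$ is faithful, $M=M_\omega$ is a
factor, $\pi_\omega(A^Z)$ is irreducible, and the conclusion of Lemma 4.3 holds. Each of these
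conditions is generic. We check the hypotheses of Proposition 3.6.

An element of $(M^Z)'\cap M$ is decomposable, and almost all its values commute with
$\pi_\omega(A^Z)$, because $A^Z$ is $G$-invariant. So it lies in $L^\infty(G)\cap M=\C$.

Let $L$ be the normal subgroup of those $g$ for which $\alpha_g$ is inner on $M$. By the previous
paragraph, $L\cap Z$ is trivial, so $L$ commutes with $Z$. Hence $[L,G^0]$ is an arcwise connected
normal subgroup of the compact semisimple group $[G^0,G^0]$. By Yamabe's theorem [26], it is the
analytic subgroup of an ideal of the Lie algebra, and is therefore closed. It is also normal in $G$
and contained in $L$, so it is trivial by Lemma 4.3. Thus $L$ lies in the centraliser of $G^0$, a
compact Lie group with identity component $Z$. As $L\cap Z$ is trivial, $L$ is finite. By Lemma 4.3
again, $L$ is trivial.

Proposition 3.6 now gives $\Pi_\omega(A^G)'\cap\Pi_\omega(A)''=\C$. Since $\Pi_\omega$ is faithful,
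$\alpha$ is quasi-product by Theorem 2.4.

\st{Remark 4.5}
(a) Even for simple $A$ and semisimple $G$, the fixed point algebra need not be simple. The product
action of $SO(3)$ on $M_2(\C)^{\otimes\infty}$ is pointwise outer. Its fixed point algebra is
generated by the permutations of the tensor factors, and has a character. So neither $A^G$ nor
$A\rtimes G$ is simple, and the hypothesis of [12] fails.
\par\noindent
(b) Condition (b) of the theorem cannot be omitted. Take a minimal homeomorphism of an infinite
compact metric space $Y$ with no non-constant continuous eigenfunction. Consider the dual action of
the circle on the simple algebra $A=C(Y)\rtimes\mathbb Z$. A unitary implementing $\alpha_z$ lies in
the maximal abelian subalgebra $C(Y)$ and is an eigenfunction, so $z=1$. Thus the action is pointwise
outer, but its fixed point algebra $C(Y)$ is not prime.

\sect{5. Some applications of the main theorem}

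For finite groups, the primeness in the next result goes back to Rieffel [21] (see also [19]), and
part (b) is a theorem of Peligrad [20]. Note that $H$ may be a torus, in contrast with Remark 4.5(b).

\st{Corollary 5.1}
Let $G$ be a compact Lie group with semisimple Lie algebra, acting on a non-zero separable prime
$C^*$-algebra $A$. Suppose that $\alpha_g$ is properly outer for every $g\neq e$. Then for every closed
subgroup $H$ of $G$,
\par\noindent
(a) $A\rtimes H$ and $A^H$ are prime, and $A^H$ is Morita equivalent to an essential ideal of
$A\rtimes H$;
\par\noindent
(b) $A'\cap M_\loc(A\rtimes H)=\C$;
\par\noindent
(c) $A$ has an $H$-invariant pure state, and every irreducible representation of $H$ occurs in $A$;
\par\noindent
(d) $A^H$ is antiliminal if $H$ is non-trivial.
\pf
By Theorem 4.4, the action of $G$ is quasi-product, and hence so is that of $H$. Let $\Lambda=(\pi,u)$
be the faithful irreducible representation of $A\rtimes H$ given by Theorem 2.4(iv). Then $A\rtimes H$
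is prime, and the rest of (a) follows from the Morita equivalence between $A^H$ and $I$. Part (b) holds
because $\Lambda$ extends faithfully to the local multiplier algebra and $\pi$ is irreducible. For (c),
note that $u$ is faithful on $C^*(H)$, so every irreducible representation occurs in the GNS space of
the invariant state. Finally, a non-zero liminal ideal would be mapped by $\Lambda$ onto the compact
operators. This is excluded by Lemma 2.3, and (d) follows by Morita equivalence.

\st{Corollary 5.2}
Let $G$ be a connected simple compact Lie group with trivial centre, such as $SO(3)$ or $PU(n)$. For any
action $\alpha$ of $G$ on a separable simple $C^*$-algebra, either every $\alpha_g$ is inner or $\alpha$
is quasi-product.
\pf
The elements that act by inner automorphisms form a normal subgroup, and $G$ is simple as an abstract
group. If this subgroup is trivial, Theorem 4.4 applies.

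\gap
By [12, Theorem 1.2], a faithful action of a second countable compact group on a separable $C^*$-algebra
is isometrically shift-absorbing if $A^G$ is a Kirchberg algebra and $(A^G)'\cap M(A)=\C$. This is the
property required in the classification theorem of Gabe and Szab\'o [9]. Since a quasi-product action
satisfies $(A^G)'\cap M(A)=\C$, we obtain the following.

\st{Corollary 5.3}
Let $\alpha$ be a pointwise outer action of a compact Lie group with semisimple Lie algebra on a separable
simple $C^*$-algebra. If the fixed point algebra is a Kirchberg algebra, then $\alpha$ is isometrically
shift-absorbing.

\sect{REFERENCES:}

\rf{1} C. A. Akemann, J. Anderson and G. K. Pedersen, Excising states of $C^*$-algebras, Canad. J. Math.,
38 (1986), 1239--1260.
\rf{2} P. Ara and M. Mathieu, Local multipliers of $C^*$-algebras, Springer, 2003.
\rf{3} H. Araki, R. Haag, D. Kastler and M. Takesaki, Extension of KMS states and chemical potential,
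Comm. Math. Phys., 53 (1977), 97--134.
\rf{4} H. Araki and S. Yamagami, An inequality for Hilbert--Schmidt norm, Comm. Math. Phys., 81 (1981),
89--96.
\rf{5} O. Bratteli, G. A. Elliott, D. E. Evans and A. Kishimoto, Quasi-product actions of a compact
abelian group on a $C^*$-algebra, Tohoku Math. J., 41 (1989), 133--161.
\rf{6} O. Bratteli, G. A. Elliott and A. Kishimoto, Quasi-product actions of a compact group on a
$C^*$-algebra, J. Funct. Anal., 115 (1993), 313--343.
\rf{7} J. Dixmier, $C^*$-algebras, North-Holland, 1977.
\rf{8} P. Eymard, L'alg\`ebre de Fourier d'un groupe localement compact, Bull. Soc. Math. France, 92
(1964), 181--236.
\rf{9} J. Gabe and G. Szab\'o, The dynamical Kirchberg--Phillips theorem, Acta Math., 232 (2024), 1--77.
\rf{10} R. H{\o}egh-Krohn, M. B. Landstad and E. St{\o}rmer, Compact ergodic groups of automorphisms,
Ann. of Math., 114 (1981), 75--86.
\rf{11} M. Izumi, Inclusions of simple $C^*$-algebras, J. Reine Angew. Math., 547 (2002), 97--138.
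\rf{12} M. Izumi, Minimal compact group actions on $C^*$-algebras with simple fixed point algebras,
arXiv:2405.03231.
\rf{13} A. S. Kechris, Classical descriptive set theory, Springer, 1995.
\rf{14} A. Kishimoto, Outer automorphisms and reduced crossed products of simple $C^*$-algebras, Comm.
Math. Phys., 81 (1981), 429--435.
\rf{15} B. K. Kwa\'sniewski and R. Meyer, Aperiodicity: the almost extension property and uniqueness of
pseudo-expectations, Int. Math. Res. Not. (2022), 14384--14426.
\rf{16} E. C. Lance, Hilbert $C^*$-modules, Cambridge University Press, 1995.
\rf{17} Y. Nakagami and M. Takesaki, Duality for crossed products of von Neumann algebras, Lecture Notes
in Math. 731, Springer, 1979.
\rf{18} C. K. Ng, Morita equivalences between fixed point algebras and crossed products, arXiv preprint,
September 1997.
\rf{19} D. Olesen and G. K. Pedersen, Applications of the Connes spectrum to $C^*$-dynamical systems III,
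J. Funct. Anal., 45 (1982), 357--390.
\rf{20} C. Peligrad, Properly outer and strictly outer actions of finite groups on prime $C^*$-algebras,
arXiv:2303.04232.
\rf{21} M. A. Rieffel, Actions of finite groups on $C^*$-algebras, Math. Scand., 47 (1980), 157--176.
\rf{22} J. Rosenberg, Appendix to O. Bratteli's paper on ``Crossed products of UHF algebras'', Duke Math.
J., 46 (1979), 25--26.
\rf{23} M. Takesaki, Theory of operator algebras II, Springer, 2003.
\rf{24} P. P. Varj\'u, Random walks in compact groups, Doc. Math., 18 (2013), 1137--1175.
\rf{25} A. Wassermann, Ergodic actions of compact groups on operator algebras III: Classification for
$SU(2)$, Invent. Math., 93 (1988), 309--354.
\rf{26} H. Yamabe, On an arcwise connected subgroup of a Lie group, Osaka Math. J., 2 (1950), 13--14.

\end{document}
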